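\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\caA}{\mathcal A}
\newcommand{\caB}{\mathcal B}
\newcommand{\caD}{\mathcal D}
\newcommand{\caG}{\mathcal G}
\newcommand{\caJ}{\mathcal J}
\newcommand{\caK}{\mathcal K}
\newcommand{\caN}{\mathcal N}
\newcommand{\caR}{\mathcal R}
\newcommand{\caS}{\mathcal S}
\newcommand{\caT}{\mathcal T}
\newcommand{\bbL}{\mathbb L}

\begin{document}

\title{Quasi-localization up to Basko's time $e^{c(\log W)^3}$, for disordered oscillators and quantum spins in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
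\maketitle

\begin{abstract}
Basko predicted that a chain of anharmonic oscillators with disorder strength $W\gg1$ thermalizes on a time scale $e^{C(\log W)^3}$. Perturbation theory that avoids resonances cannot go beyond $e^{C(\log W)^2}$. We prove the lower bound in Basko's law, for his model and with his dependence on hopping and nonlinearity. In equilibrium, and in any dimension, a typical oscillator keeps its action up to the time $e^{c(\log W)^3}$. In one dimension the time-integrated current stays small for equally long. We prove the same lifetime for a typical spin of a strongly disordered quantum system at infinite temperature, in any dimension and for every finite-range interaction. The proof allows high-order resonances to occur and shows that they stay confined.
\end{abstract}

\section{Introduction}

\subsection{The time scale of quasi-localization}

A strongly disordered lattice system forgets its initial condition very slowly. One speaks of quasi-localization when the memory outlasts every power of the disorder strength $W$. In quantum chains the memory may last forever, which is many-body localization \cite{Imbrie,DGHP,Huv26}. For classical anharmonic oscillators \cite{OPH,Basko}, and for quantum spins in dimension $d\ge2$ \cite{DH17,GH}, it is expected to be lost in the end. For these systems the basic quantitative question is how long this takes.

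Basko \cite{Basko} gave a detailed, non-rigorous answer for the discrete nonlinear Schr\"odinger chain. Let $J$ be the hopping and $g$ the nonlinearity, both in units of the disorder. He argued that chaos lives in rare spots, which migrate by Arnold diffusion, and he obtained transport coefficients of the form
\begin{equation}\label{eq:basko}
\exp\Big(-C\log^2\frac1{J^pg}\,\log\frac1g\Big),
\end{equation}
with $p$ of order one. For $J=g=1/W$, this corresponds to a time $e^{C(\log W)^3}$.

\subsection{The barrier at $(\log W)^2$}

De Roeck, Huveneers, Meeus and Pro\'sniak \cite{DHMP} proved quasi-localization of the disordered quantum chain up to the time $e^{c(\log W)^{2-\epsilon}}$, and compared their exponent with Basko's. The exponent $2$ is a real obstacle for such an approach. At order $n$ there are exponentially many energy denominators, so the smallest of them is exponentially small in $n$. Around $n\approx\log W$ it drops below the frequency shifts produced by the interaction. From there on, whether a process is resonant depends on the state. A scheme that excludes resonances for all states by means of bare denominators must stop at this order, with an error $W^{-n}\approx e^{-(\log W)^2}$.

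In this paper we pass the barrier. For Basko's model we obtain a lower bound on the relaxation time that matches \eqref{eq:basko} up to the constant in the exponent, in a wide range of $J\le g$. The same mechanism gives the time $e^{c(\log W)^3}$ for the model of \cite{DHMP} in every dimension.

\subsection{Earlier work}

For classical systems at positive energy density, superpolynomial bounds were proven in \cite{Huv13,DH15,DHP}. Long-time stability of finite-energy solutions was studied in \cite{BFG,WZ,CSZ}. For quantum systems in any dimension, see \cite{DH14} and the recent Lieb-Robinson bounds of \cite{MLL}. To our knowledge, none of the times reached for these models, in the classical case or in $d\ge2$, exceeds $e^{C(\log W)^2}$. Quantum chains are different: there, stretched-exponential lifetimes can be deduced from \cite{DGHP}. Our theorem on spins is therefore new only for $d\ge2$.

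Several ingredients of the proof are borrowed. The two orders $\log W$ and $(\log W)^2$ are suggested by Basko's heuristics. Our first transformation is a variant of the one in \cite{DHMP}, and the iteration is the usual one of averaging theory \cite{Nei}. The smooth regularization of denominators is familiar from quasi-adiabatic continuation \cite{HW}. Trapping in a resonance by convexity comes from Nekhoroshev theory \cite{Nek,BG}, and we measure multiple resonances with lattice volumes as P\"oschel does \cite{Pos}. The idea that transport requires clusters of many resonances, which are rare in equilibrium, is due to De Roeck and Huveneers \cite{DH14,DH15}. Invariance of the Gibbs measure was also used in averaging in \cite{CM}. What we add is a second transformation with renormalized frequencies, and a confinement argument that works up to order $(\log W)^2$ with an arbitrary environment attached.

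\subsection{What is not proven}

We prove no upper bound on the relaxation time, so the sharpness of our bound for oscillators rests on Basko's argument. We do not claim sharpness for spins, and we do not prove many-body localization. Unlike the operator-norm bounds in \cite{DHMP}, our estimates concern typical states.

\section{Setup}

Let $\bbL\subset\mathbb Z^d$ be a finite box. No constant will depend on its size. Distances are taken in the sup-metric. The fields $h_x$, $x\in\bbL$, are i.i.d.\ and uniform on $[0,1]$. We write $\Prob$ and $\mathbb E$ for their law and expectation.

\subsection{Oscillators}

Let $\psi_x\in\mathbb C$ and let $I_x=|\psi_x|^2$ be the action at $x$. The Hamiltonian is
\begin{equation}\label{eq:osc}
H=\sum_x\Big(h_xI_x+\frac g2I_x^2\Big)-J\sum_{\langle x,y\rangle}(\bar\psi_x\psi_y+\bar\psi_y\psi_x),
\end{equation}
where the last sum runs over nearest neighbours. The equations of motion are $\iu\dot\psi_x=\partial H/\partial\bar\psi_x$. They conserve $H$ and $\sum_xI_x$. The initial condition is drawn from the invariant Gibbs measure
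\[
\nu(d\psi)\propto e^{-\beta H-\sum_xI_x}\,d\psi,\qquad \beta\in[0,1],
\]
whose expectation is written $\langle\cdot\rangle$. The actions are of order one at every site.

\subsection{Spins}

Put a spin $1/2$ at each site, with Pauli matrix $Z_x$, and let
\begin{equation}\label{eq:spin}
H=\sum_x(h_xZ_x+JV_x).
\end{equation}
The $V_x$ are arbitrary non-random Hermitian operators with $\|V_x\|\le1$, supported within distance $R$ of $x$. We write $\operatorname{tr}$ for the normalized trace, which is the infinite-temperature state, and $\|f\|_2=(\operatorname{tr}f^*f)^{1/2}$.

\section{Results}

\subsection{Quasi-conserved quantities}

\begin{theorem}[Basko's time for oscillators]\label{thm:osc}
There are $\gamma,c,J_*>0$, depending only on $d$, with the following property. Let $J\le J_*$ and $J\le g\le(\log\frac1J)^{-\gamma}$, and set
\[
T=\exp\Big(c\,\log^2\frac1J\,\log\frac1g\Big).
\]
For each site $x$ there is an event $\caA_x$, determined by the fields within distance $(\log\frac1J)^4$ of $x$, such that $\Prob(\caA_x)\ge1-2g^{1/40}$ and, for $h\in\caA_x$ and all $\beta\in[0,1]$,
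\[
\nu\Big(\sup_{0\le t\le T}|I_x(t)-I_x(0)|>J^{1/4}\Big)\le T^{-8}.
\]
\end{theorem}

For $J\le g$ the logarithms of $J^pg$ and of $J$ are comparable. Hence $1/T$ has the form \eqref{eq:basko}. For $J=g=1/W$ we get $T=e^{c(\log W)^3}$.

\begin{theorem}[The same time for spins]\label{thm:spin}
There are $c,J_*>0$, depending only on $d$ and $R$, with the following property. Let $J\le J_*$ and $T=\exp(c\log^3\frac1J)$. For each site $x$, with probability at least $1-J^{1/50}$, there is a Hermitian operator $\tau_x$ such that
\begin{enumerate}
\item $\|\tau_x\|\le1$, and $\tau_x$ is supported within distance $(\log\frac1J)^4$ of $x$;
\item $\|\tau_x-Z_x\|_2\le J^{1/4}$;
\item $\|[H,\tau_x]\|_2\le T^{-2}$.
\end{enumerate}
In particular, $\operatorname{tr}(Z_x(t)Z_x)\ge1-5J^{1/2}$ for all $|t|\le T$.
\end{theorem}

The last claim follows from items 2 and 3. Indeed, they give $\|Z_x(t)-Z_x\|_2\le2J^{1/4}+|t|T^{-2}$, and $\operatorname{tr}(Z_x(t)Z_x)=1-\frac12\|Z_x(t)-Z_x\|_2^2$.

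\subsection{Slowness of transport}

For the oscillator chain, the time-integrated current through the bond $(x,x+1)$ is
\[
\caJ_x(t)=\sum_{y\le x}\big(I_y(0)-I_y(t)\big).
\]

\begin{theorem}[Slow transport]\label{thm:current}
Let $d=1$, in the setting of Theorem \ref{thm:osc}. If $h\in\caA_x$, then
\[
\nu\Big(\sup_{0\le t\le T}|\caJ_x(t)|>J^{1/4}\Big)\le T^{-8}.
\]
Moreover, $\mathbb E\langle\caJ_x(t)^2\rangle\le g^{1/50}$ for every $x$ and all $0\le t\le T$.
\end{theorem}

In a chain with diffusion constant $\mathsf D$ one expects $\langle\caJ_x(t)^2\rangle\approx\sqrt{\mathsf Dt}$. In that reading, the diffusion constant observed at time $T$ is at most of order $1/T$.

\section{Cartoon of the proof}

Take $g=J$ and write $L=\log(1/J)$.

\subsection{Two transformations}

We work in a window of size $L^4$ around the given site. With high probability, all bare denominators up to order $n_0\approx L$ in the window exceed a small power of $J$. A first transformation then brings the Hamiltonian to the form
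\[
D+O(e^{-cL^2}),
\]
where $D$ is a function of the actions or of the $Z_x$.

Next we perturb around $D$ and keep its full dependence on the state. The perturbation is now so small that we can afford a resonance threshold $\delta\approx e^{-c'L^2}$. There are $e^{Cn}$ processes up to order $n$, so resonances remain rare in phase space up to order $n\approx\log(1/\delta)\approx L^2$. A second transformation removes the non-resonant terms up to this order. Its error is $J^{cn}\approx e^{-cL^3}$.

\subsection{Treatment of resonances}

The remaining resonances occupy a fraction of phase space of order $e^{-cL^2}$. This is far too much to be discarded on our time scale. Also, the outside of the window keeps shifting the frequencies near its boundary.

For oscillators, we follow the resonances linked to the central site. By convexity, a family of resonances stays resonant, and the actions stay trapped, until a new independent resonance joins it. The family can therefore only grow. Escape requires $m\approx L$ simultaneous resonances, which has probability $\delta^{cm}\approx e^{-cL^3}$. By stationarity this does not happen before time $T$.

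For spins, one resonant flip can detune another. We show instead that the boundary can affect the central spin only if the set of configurations reachable by resonant flips has affine dimension at least $m$. This is equally unlikely.

\subsection{Roadmap of the proof}

Section \ref{sec:nf} constructs the two transformations, for both models at once. Section \ref{sec:conf} contains the deterministic confinement arguments. Section \ref{sec:concl} gives the probabilistic estimates and concludes.

\section{Inductive quasi-diagonalization of $H$}\label{sec:nf}

\subsection{Conventions and parameters}

Fix a site $o$. Put $L=\log(1/J)$ and $L_0=\log(1/g)$, where $g:=J$ for spins. Constants $C,c$ depend only on $d,R$. We take $\gamma$ large and then $J$ small. Every factor $L^C$ that occurs below is then at most $g^{-1/400}$.

Let $Q,Q',Q''$ be the sets of sites within distance $L^4$, $L^4/2$, $L^4/4$ of $o$. Note that $|Q|\le L^C$. For vectors, $|\cdot|$ is the Euclidean norm.

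For spins, put $I_x=(1+Z_x)/2$, with eigenvalues $\sigma_x\in\{0,1\}$. Replace $H$ by $H/2$ plus a constant. Both models then read
\[
H=D^{(0)}+J\sum_\alpha V_\alpha,
\]
where $D^{(0)}=\sum_xh_xI_x$ for spins and $D^{(0)}=\sum_x(h_xI_x+gI_x^2/2)$ for oscillators. Each $V_\alpha$ is supported on at most $b$ sites, in a set of diameter at most $r$, where $b,r$ depend on $d,R$. Let $Q^+$ be the $r$-neighbourhood of $Q$.

For oscillators we define
\[
[f,f']=\sum_x\big(\partial_{\psi_x}f\,\partial_{\bar\psi_x}f'-\partial_{\bar\psi_x}f\,\partial_{\psi_x}f'\big),
\]
so that $\dot f=\iu[H,f]$ in both models. In this case ``Hermitian'' means real.

\paragraph{Harmonics.}
Write $f=\sum_kf_k$, where $k$ runs over integer vectors and $[I_x,f_k]=k_xf_k$. The harmonic $f_k$ is an average of $f$ over the rotations generated by the $I_x$. It vanishes unless $\supp k$ lies in the support of $f$. We call $f$ diagonal if $f=f_0$. For diagonal $D$,
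\[
[D,f_k]=D_kf_k.
\]
Here $D_k=k\cdot\nabla D(I)$ for oscillators. For spins, $D_k$ multiplies the matrix element $\langle\sigma+k|f|\sigma\rangle$ by $D(\sigma+k)-D(\sigma)$.

Call a set $r$-connected if it is connected by steps of length at most $r$. Let $\caK_j$ be the set of $k\in\mathbb Z^Q$ with $|k|_1\le bj$ whose support is contained in an $r$-connected set of at most $bj$ sites. There are at most $C^j$ such sets through a given site, and each carries at most $8^{bj}$ such vectors. Hence, for some $C_0\ge1$,
\begin{equation}\label{eq:count}
|\caK_j|\le|Q|e^{C_0j}.
\end{equation}

\paragraph{Norms.}
For spins, $\|\cdot\|_s$ is the operator norm, whatever $s$ is. For oscillators, put $M=L^4$ and treat $(\psi_x,\bar\psi_x)_{x\in Q^+}$ as independent complex variables. Let $\caD$ be the set of physical points with $I_x\le M$ for all $x\in Q^+$. Let $\caD_s$ be its open complex neighbourhood of width $s$ in the sup-metric, and let $\|f\|_s=\sup_{\caD_s}|f|$ for holomorphic $f$. In both cases $\|f_k\|_s\le\|f\|_s$.

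\paragraph{Parameters.}
With $C_1=C_0+2$, set
\begin{gather*}
n_0=\Big\lfloor\frac{L_0}{80C_0}\Big\rfloor,\qquad \delta=J^{n_0/100},\qquad n=\Big\lfloor\frac{\log(1/\delta)}{8C_1}\Big\rfloor,\\
\eta=J^{n/4},\qquad \ell=5rn,\qquad m=\lceil L\rceil,\qquad \bar\delta=L^2\delta .
\end{gather*}
Then $\log(1/\delta)$ is comparable to $LL_0$, and $\log(1/\eta)$ is comparable to $L^2L_0$. We choose $c$ in the theorems so that $T\le\eta^{-1/4}$. We will use that
\begin{equation}\label{eq:par}
\log|Q|\le n_0<n\le L^2,\qquad J^{-1},\,e^{CL\log L}\le\delta^{-1/20},\qquad \eta\le\delta^{cL},\qquad\delta^{m/5}\le\eta^6 .
\end{equation}

\subsection{The inductive step and its bounds}

Let $A$ be supported in $Q$, let $0<2\rho<s\le1$, and assume $\|A\|_s\le\rho^2/4$. Then
\begin{equation}\label{eq:flow}
\|(e^{t\,\ad_A}-1)f\|_{s-2\rho}\le4|Q|\rho^{-2}\|A\|_s\|f\|_s,\qquad0\le t\le1 .
\end{equation}
For spins this follows from the power series. For oscillators, $e^{t\,\ad_A}$ is composition with the flow of $A$. By Cauchy's estimate the flow moves points by at most $\|A\|_s/\rho$, so it maps $\caD_{s-2\rho}$ into $\caD_{s-\rho}$. Then \eqref{eq:flow} follows from $\|[A,f]\|_{s-\rho}\le2|Q|\rho^{-2}\|A\|_s\|f\|_s$.

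Given a diagonal $D$ supported in $Q$, a finite set $\mathsf K=-\mathsf K\subset\mathbb Z^Q$ and an odd function $\varphi$, define
\begin{equation}\label{eq:SR}
\caS f=\sum_{k\in\mathsf K}\varphi(D_k)f_k,\qquad\caR f=f-[D,\caS f].
\end{equation}

\begin{lemma}\label{lem:iter}
Suppose that $\caS$ and $\caR$ are bounded by $\Gamma\ge1$ in all norms $\|\cdot\|_s$ with $s\le s_0\le1$. Let $P(\lambda)$ be supported in $Q$ and holomorphic for $|\lambda|\le1$, with $\|P(\lambda)\|_{s_0}\le\theta$ and $P(\lambda)=O(\lambda^q)$. Let $p\ge1$ and $\rho=s_0/(4p)$, and assume
\[
\kappa:=100|Q|\Gamma^2\theta\rho^{-2}\le1 .
\]
Then there is a map $\caT(\lambda)=e^{\ad_{A_{p-1}}}\cdots e^{\ad_{A_0}}$, holomorphic in $\lambda$, such that
\[
\caT(D+P)=D+\caR F+P_p,\qquad P_p=O(\lambda^{(p+1)q}),
\]
and
\[
\|F\|_{s_0/2}\le2\theta,\qquad\|P_p\|_{s_0/2}\le\theta,\qquad\|\caT f-f\|_{s_0/2}\le\frac\kappa\Gamma\|f\|_{s_0}.
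\]
For oscillators, the flows together move each coordinate by at most $\kappa/\Gamma$.
\end{lemma}

\begin{proof}
Put $P_0=P$, $A_i=\caS P_i$ and $Y_i=\caR(P_0+\dots+P_{i-1})$. Since $[A_i,D]=\caR P_i-P_i$, we have
\[
e^{\ad_{A_i}}(D+Y_i+P_i)=D+Y_{i+1}+P_{i+1},
\]
where
\begin{equation}\label{eq:rec}
P_{i+1}=(e^{\ad_{A_i}}-1)(Y_i+P_i)+\int_0^1(e^{t\,\ad_{A_i}}-1)(\caR P_i-P_i)\,dt .
\end{equation}
Assume $\|P_{i'}\|_{s_0-2i'\rho}\le2^{-i'}\theta$ for $i'\le i$. Then $\|A_i\|\le2^{-i}\Gamma\theta$ and $\|Y_i\|\le2\Gamma\theta$ at width $s_0-2i\rho$. By \eqref{eq:flow}, at the next width,
\[
\|P_{i+1}\|\le4|Q|\rho^{-2}\cdot2^{-i}\Gamma\theta\cdot5\Gamma\theta\le2^{-i-1}\theta .
\]
Formula \eqref{eq:rec} also gives $P_i=O(\lambda^{(i+1)q})$. Take $F=\sum_{i<p}P_i$. The bounds on $\caT$ follow by summing over $i$.
\end{proof}

In both applications, $D$ and $P(\lambda)$ are Hermitian for real $\lambda$, and $\varphi$ is real. The $A_i$ are then anti-Hermitian. So $\caT$ is a unitary conjugation for spins, and composition with a real canonical map for oscillators.

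We call the Taylor coefficient of $\lambda^j$ the part of grade $j$. By \eqref{eq:rec}, all Taylor coefficients arise from those of $P$ through finitely many brackets and applications of $\caS,\caR$. No bracket with $D$ occurs.

\subsection{First transformation: bare denominators}

Define the event
\[
\caA_o=\big\{\,|k\cdot h|\ge g^{1/20}\ \text{ for all }k\in\caK_{n_0}\setminus\{0\}\,\big\}.
\]
By \eqref{eq:count}, $|\caK_{n_0}|\le g^{-1/40}$. Hence $\Prob(\caA_o)\ge1-2g^{1/40}$. From now on $h\in\caA_o$.

Let $D^{(0)}_Q$ and $V_Q$ collect the terms of $D^{(0)}$ and of $\sum_\alpha V_\alpha$ that are supported in $Q$. Apply Lemma \ref{lem:iter} to $D^{(0)}_Q$, with
\[
P(\lambda)=\lambda J^{1/2}V_Q,\quad\mathsf K=\caK_{n_0}\setminus\{0\},\quad\varphi(z)=1/z,\quad s_0=1,\quad q=1,\quad p=n_0 .
\]
The physical value of the parameter is $\lambda_0=J^{1/2}$. For $k\in\mathsf K$, the denominator differs from $k\cdot h$ by at most $gL^C$, so its modulus is at least $g^{1/20}/2$. We can thus take $\Gamma=J^{-1/10}$ and $\theta=J^{1/2}L^C$. This gives $\kappa\le1$ and $\kappa/\Gamma\le J^{2/5}L^C$. We obtain
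\begin{equation}\label{eq:step1}
\caT_1(\lambda)\big(D_Q^{(0)}+P(\lambda)\big)=D^{(0)}_Q+\sum_{j\ge1}\lambda^jG_j,\qquad\|G_j\|_{1/2}\le3\Gamma\theta\le J^{1/3}.
\end{equation}

Since $D^{(0)}$ is a sum of on-site terms, $\caS$ and $\caR$ do not enlarge supports. So every part of grade $j$ is a sum of terms built from $j$ overlapping $V_\alpha$'s. These terms have diameter at most $rj$, and their harmonics lie in $\caK_j$. The map $\caR$ deletes the harmonics in $\mathsf K$. Hence $G_j$ is diagonal for $j\le n_0$. We define the renormalized diagonal Hamiltonian
\[
D=D^{(0)}_Q+\sum_{j\le n_0}\lambda_0^jG_j .
\]
It is a sum of terms of diameter at most $rn_0$.

\begin{lemma}\label{lem:D}
For oscillators, $D$ is a holomorphic function of $I$ within distance $1/4$ of $[0,M]^Q$. Within distance $1/8$,
\begin{equation}\label{eq:hess}
\|\nabla^2D(I)-g\,\mathrm{Id}\|\le gJ^{1/4}.
\end{equation}
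For spins, $D(\sigma)=h\cdot\sigma+u_\sigma(h)$, where
\begin{equation}\label{eq:lip}
|u_\sigma(h)-u_\sigma(h')|\le J^{3/4}|h-h'|\qquad\text{for all }h,h'\in\caA_o .
\end{equation}
\end{lemma}

\begin{proof}
For oscillators, $G_j$ is a polynomial in $\psi,\bar\psi$ divided by a product of non-vanishing denominators $k\cdot(h+gI)$. When diagonal, it is a rational function of $I$. Every complex $I$ at distance less than $1/4$ from $[0,M]^Q$ is attained on $\caD_{1/2}$, by giving both variables a suitable value of $\sqrt{I_x}$. The hopping has no diagonal part, so $G_1=0$. Therefore $|D-D_Q^{(0)}|\le2J^{4/3}$ there. Cauchy's estimate and $J\le g$ give \eqref{eq:hess}.

For spins, the construction of \eqref{eq:step1} goes through for complex $h$ within sup-distance $w=g^{1/20}/(2bn_0)$ of $\caA_o$. On that set $u_\sigma$ is holomorphic and $|u_\sigma|\le2J^{5/6}$. Hence
\[
|u_\sigma(h)-u_\sigma(h')|\le4J^{5/6}w^{-1}|h-h'|_\infty\qquad\text{on }\caA_o .
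\]
This is Schwarz's lemma if $|h-h'|_\infty<w$, and it is trivial otherwise.
\end{proof}

\subsection{Second transformation: renormalized denominators}

Let $\caK$ be the set of sums $k=k_1+\dots+k_s$ such that
\[
k_i\in\caK_{j_i},\qquad j_i>n_0,\qquad\sum_ij_i\le n,\qquad\operatorname{diam}\supp k\le\ell .
\]
This set is non-random and symmetric, and it contains $0$. There are at most $2^n$ sequences $(j_i)$, and $|\caK_{j_i}|\le e^{(C_0+1)j_i}$ by \eqref{eq:count} and \eqref{eq:par}. Therefore
\begin{equation}\label{eq:K}
|\caK|\le e^{C_1n}\le\delta^{-1/8},\qquad|k|\le bn\quad\text{for }k\in\caK .
\end{equation}

Apply Lemma \ref{lem:iter} to $D$, with parameter $\mu$ and
\begin{gather*}
P(\mu)=\sum_{j>n_0}\mu^jJ^{j/4}G_j,\qquad\mathsf K=\caK,\qquad\varphi(z)=\frac{1-e^{-z^2/\delta^2}}z,\\
s_0=\delta^2,\qquad q=n_0+1,\qquad p=n .
\end{gather*}
At the physical value $\mu_0=J^{1/4}$, the sum $D+P(\mu_0)$ equals \eqref{eq:step1} at $\lambda_0$.

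For oscillators, \eqref{eq:hess} shows that on $\caD_{\delta^2}$ the function $D_k$ differs by at most $\delta$ from its value at the nearby physical point. So $|\operatorname{Im}D_k|\le\delta$. On this strip $|\varphi|\le4/\delta$ and $|e^{-z^2/\delta^2}|\le e$. In both models we can thus take $\Gamma=\delta^{-2}$ and $\theta=J^{n_0/4}=\delta^{25}$, and then $\kappa\le\delta^{16}$. Call the resulting map $\caT_2(\mu)$.

\begin{lemma}\label{lem:loc}
In this second application, the parts of grade $j$ of $P_i$, $A_i$ and $\caR P_i$ are sums of terms of diameter at most $5rj$. For $j\le n$ their harmonics lie in $\caK$.
\end{lemma}

\begin{proof}
We claim that the terms of grade $j$ in $P_i$ have diameter at most $5rj-4rq$. For $P_0$ this holds because $rj\le5rj-4rq$ when $j\ge q$. The function $D_k$ is supported within distance $rq$ of $\supp k$. So $\caS$ and $\caR$ produce terms of diameter at most $5rj-2rq$. By \eqref{eq:rec}, a term of $P_{i+1}$ is a nested bracket of at least two terms obeying this last bound. Diameters and grades add under brackets, which proves the claim. Harmonics also add under brackets, and $\caS,\caR$ preserve them. This gives the second statement.
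\end{proof}

\subsection{The normal form}

Let $\caT=\caT_2(\mu_0)\caT_1(\lambda_0)$. From here on, $\|\cdot\|$ stands for $\|\cdot\|_{\delta^2/2}$.

\begin{proposition}\label{prop:nf}
For $h\in\caA_o$,
\[
\caT H=D+Y+B+E,\qquad Y=\sum_{k\in\caK}Y_k,\qquad Y_k=e^{-D_k^2/\delta^2}F_k,
\]
with the following properties.
\begin{enumerate}
\item $D$ and $Y$ are Hermitian, are supported in $Q$, and are sums of terms of diameter at most $\ell$. Also $\|F_k\|\le\delta^{25}$.
\item $B$ is supported outside $Q'$, and $\|E\|\le5\eta$.
\item For spins, $\caT$ is conjugation by a unitary supported in $Q$, and $\|\caT f-f\|\le J^{1/3}\|f\|$.
\item For oscillators, $\caT f=f\circ\Phi$. The canonical map $\Phi$ acts only on the variables in $Q$ and moves each by at most $J^{1/3}$. Its inverse is defined whenever $I_x\le M/2$ on $Q^+$, and takes values in $\caD$.
\end{enumerate}
\end{proposition}

\begin{proof}
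In the output $D+\caR F+P_p$ of the second transformation, keep the grades $j\le n$ and set $\mu=\mu_0$. By Cauchy's estimate in $\mu$, the discarded part has norm at most $\eta$, and the truncated $F$ has norm at most $\delta^{25}$. By Lemma \ref{lem:loc} and \eqref{eq:SR}, $\caR$ multiplies each harmonic of the truncated $F$ by $e^{-D_k^2/\delta^2}$. This gives $D+Y$ and item 1.

The terms of $H$ that do not meet $Q$ are unchanged, and we put them in $B$. Let $H_\partial$ be the sum of the terms that meet both $Q$ and its complement, so $\|H_\partial\|_1\le1$. Truncate $\caT_1(\lambda)H_\partial$ at grade $n$ and set $\lambda=\lambda_0$. Then apply $\caT_2(\mu)$, truncate at grade $n$ and set $\mu=\mu_0$. Each truncation costs at most $\eta$, and $\caT_2$ has norm at most $2$. The result is supported within distance $r+6rn<L^4/2$ of $\bbL\setminus Q$, and we add it to $B$. This proves item 2.

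Items 3 and 4 follow from the bounds on $\kappa/\Gamma$. The inverse of $\Phi$ is obtained by running the real flows backwards.
\end{proof}

By item 1, if $k\ne0$ and $Y_k$ acts on a site $x$, then $\supp k$ lies within distance $\ell$ of $x$.

\section{Confinement of resonances}\label{sec:conf}

\subsection{Oscillators}\label{sec:trap}

In this subsection, $\psi$ and $I$ denote the new variables. We consider a trajectory of $\caT H$ that stays in $\caD$ for $0\le t\le\eta^{-1/4}$. We write $O^*(\xi)$ for a quantity bounded by $\delta^{-C}\xi$. By \eqref{eq:par}, a factor $\delta^{-C}$ is smaller than any fixed negative power of $\eta$.

Let $\Omega=\nabla D(I)$. We say that $k\in\caK$ is \emph{resonant} at a point if $|k\cdot\Omega|\le\bar\delta$ there. If $k$ is not resonant, then $|Y_k|\le e^{-L^4/2}$ on the polydisc of radius $\delta^2/2$ around that point. By Cauchy's estimate and \eqref{eq:K}, the non-resonant $Y_k$ together with $E$ therefore contribute $O^*(\eta)$ to the equations of motion. The term $B$ does not contribute in $Q'$. In particular,
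\begin{equation}\label{eq:Idot}
\dot I_x=-\iu\sum_{k\text{ resonant}}k_xY_k+O^*(\eta),\qquad|\dot I_x|\le\delta^{10},\qquad x\in Q'.
\end{equation}

Let $\Lambda\subset\mathbb R^Q$ be a subspace spanned by elements of $\caK$, possibly $\{0\}$, and let $\Pi_\Lambda$ be the orthogonal projection on it. Let $S$ be the union of the supports of its elements. Let $N=N(\Lambda)$ be the set of sites within distance $\ell$ of $S\cup\{o\}$. We call $k\in\caK$ \emph{new} for $\Lambda$ if $k\notin\Lambda$ and $\supp k$ meets $N$.

\begin{lemma}[Trapping]\label{lem:trap}
Suppose that $N\subset Q'$ and that no new $k$ is resonant during $[t_0,t_1)$. Put $a=|\Pi_\Lambda\Omega(t_0)|$. Then, for $t\in[t_0,t_1]$,
\[
|I_N(t)-I_N(t_0)|\le\frac{5(a+\delta)}g,\qquad|\Pi_\Lambda\Omega(t)|\le11(a+\delta).
\]
\end{lemma}

\begin{proof}
For $x\in N$, only $k\in\Lambda$ contribute to the sum in \eqref{eq:Idot}. Hence
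\begin{equation}\label{eq:plane}
I_N(t)-I_N(t_0)\in\Lambda+O^*(\eta^{3/4}).
\end{equation}
In particular, $I_y$ changes by $O^*(\eta^{3/4})$ for $y\in N\setminus S$, and so $|\psi_y|$ changes by $O^*(\eta^{3/8})$.

Let $K=D+\sum_{k\in\caK\cap\Lambda}Y_k$. If $k\notin\Lambda$ and $Y_k$ acts on a site of $S$, then $k$ is new. Therefore
\[
\iu\dot\psi_x=\partial_{\bar\psi_x}K+O^*(\eta),\qquad x\in S.
\]
The function $K$ is invariant under rotations at sites outside $S$, and its terms have diameter at most $\ell$. So $\partial_{\bar\psi_x}K$ depends only on $\psi_S$ and on the moduli $|\psi_y|$, $y\in N\setminus S$. Freeze the other variables by setting
\[
\widetilde K(\psi_S)=K(\psi_S,\psi_{Q\setminus S}(t_0)).
\]
The first and second derivatives of $K$ are $O^*(1)$, by Cauchy's estimate. It follows that $\iu\dot\psi_x=\partial_{\bar\psi_x}\widetilde K+O^*(\eta^{3/8})$ for $x\in S$. Thus $\widetilde K(\psi_S(t))$ changes by $O^*(\eta^{1/8})\le\delta^2$ over the whole interval.

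Let $v=I_S(t)-I_S(t_0)$, extended by zero. Since $|K-D|\le\delta^2$, we get
\[
D(I(t_0)+v)-D(I(t_0))\le3\delta^2 .
\]
By \eqref{eq:hess}, the left side is at least $\Omega(t_0)\cdot v+g|v|^2/4$. By \eqref{eq:plane}, $\Omega(t_0)\cdot v\ge-a|v|-\delta^2$. Hence $g|v|^2/4\le a|v|+4\delta^2$, which implies $|v|\le4(a+\delta)/g$. With \eqref{eq:plane}, this gives the first bound.

The vector $\Omega_S$ depends only on $I_N$, and $\|\nabla^2D\|\le2g$. So $\Omega_S$ changes by at most $10(a+\delta)$. This gives the second bound.
\end{proof}

Let $\caB$ be the set of $I\in[0,M]^Q$ such that
\[
|\Pi_\Lambda\nabla D(I)|\le2\delta^{9/10}
\]
for some $m$-dimensional subspace $\Lambda$ spanned by elements of $\caK$. For $d=1$, let $\caN=\sum_{y\le o}I_y$.

\begin{proposition}\label{prop:osc}
Suppose that $I(t)\notin\caB$ at all integer times $t\in[0,\eta^{-1/4}]$. Then $|I_o(t)-I_o(0)|\le\delta^{1/2}$ throughout this interval. If $d=1$, then also $|\caN(t)-\caN(0)|\le\delta^{1/2}$.
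\end{proposition}

\begin{proof}
Start with $t_0=0$ and $\Lambda_0=\{0\}$. Given $t_j$ and $\Lambda_j$, let $t_{j+1}$ be the first time $t\ge t_j$ at which some $k_{j+1}$ that is new for $\Lambda_j$ is resonant. Put $\Lambda_{j+1}=\Lambda_j+\mathbb Rk_{j+1}$. Stop when $j=m$, or when there is no such time in the interval. The set $N(\Lambda_j)$ lies within distance $(2j+1)\ell\le CL^3$ of $o$, hence in $Q'$. So Lemma \ref{lem:trap} applies at every stage.

Let $a_j=|\Pi_{\Lambda_j}\Omega(t_j)|$. Let $w_j$ be the volume of the parallelepiped spanned by $k_1,\dots,k_j$, with $w_0=1$. The vectors are integer, so $w_j\ge1$. Moreover,
\[
w_{j+1}/w_j=\operatorname{dist}(k_{j+1},\Lambda_j)\le bn .
\]
At time $t_{j+1}$ we have $|\Pi_{\Lambda_j}\Omega|\le11(a_j+\delta)$ and $|k_{j+1}\cdot\Omega|\le\bar\delta$. The component of $\Omega$ along $k_{j+1}-\Pi_{\Lambda_j}k_{j+1}$ is therefore at most
\[
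\frac{w_j}{w_{j+1}}\big(\bar\delta+11bn(a_j+\delta)\big).
\]
Adding the two components gives
\[
w_{j+1}a_{j+1}\le22bn\,w_j(a_j+\delta)+w_j\bar\delta\le22bn\,w_ja_j+23(bn)^{j+1}\bar\delta .
\]
By induction and \eqref{eq:par},
\[
a_j\le w_ja_j\le(45bn)^j\bar\delta\le\delta^{9/10}\qquad\text{for }j\le m .
\]

Suppose that the construction reaches $j=m$. By \eqref{eq:Idot}, $\Pi_{\Lambda_m}\Omega$ changes by at most $\delta$ in unit time. Then $I(\lfloor t_m\rfloor)\in\caB$, contrary to the hypothesis. So at most $m$ stages cover the whole interval. In each of them $I_N$ moves by at most $10\delta^{9/10}/g$. This proves the claim on $I_o$.

Now let $d=1$. The hopping has only harmonics with $\sum_xk_x=0$, and all our operations preserve this property. By its construction, $B$ is a sum of two parts with this property, one on each side of $Q'$. Hence $[B,\caN]=0$, and
\[
\dot\caN=-\iu\sum_k\Big(\sum_{y\le o}k_y\Big)Y_k+O^*(\eta).
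\]
Only those $k$ with support on both sides of the bond $(o,o+1)$ contribute. They meet $N(\Lambda_j)$, so during stage $j$ the sum can be restricted to $k\in\Lambda_j$. Comparing with \eqref{eq:Idot}, we see that $\dot\caN$ equals the time derivative of $\sum_{y\in N(\Lambda_j),\,y\le o}I_y$ up to $O^*(\eta)$. The claim on $\caN$ follows from the same bound on $I_N$.
\end{proof}

\subsection{Spins}\label{sec:flips}

A \emph{move} is a step $\sigma\to\sigma+k$ between configurations in $\{0,1\}^Q$ such that
\[
k\in\caK\setminus\{0\},\qquad|D(\sigma+k)-D(\sigma)|\le\bar\delta .
\]
Its support is $\supp k$. Moves are reversible. Whether a step is a move depends only on the spins within distance $\ell$ of its support.

Call $\sigma$ \emph{bad} if the set of configurations reachable from it by moves has affine dimension at least $m$. Let $p_{\rm bad}$ be the fraction of bad configurations.

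Let $\caG$ be the set of $\sigma$ from which no sequence of moves supported in $Q''$ changes the spin at $o$. Define the diagonal operator
\[
O=Z_o1_{\caG}.
\]
It is supported within distance $\ell$ of $Q''$, hence in $Q'$.

\begin{proposition}\label{prop:spin}
If $\sigma\to\sigma'$ is a move and $O(\sigma)\ne O(\sigma')$, then $\sigma$ is bad. Consequently,
\[
\|[\caT H,O]\|_2\le p_{\rm bad}^{1/2}+11\eta .
\]
\end{proposition}

\begin{proof}
Moves supported in $Q''$ preserve $O$. So the support of our move contains a site outside $Q''$, and all of it lies at distance more than $L^4/4-\ell$ from $o$. In particular $\sigma_o=\sigma'_o$, and exactly one of the two configurations is in $\caG$. They have the same reachable set, so we may assume $\sigma\in\caG$ and $\sigma'\notin\caG$.

Take a sequence of moves in $Q''$, starting from $\sigma'$, in which only the last move flips $o$. Link two of these moves if their supports are within distance $\ell$. Delete the moves that are not connected to the last one by links. The deleted moves do not touch the spins on which the other moves depend. So the remaining ones still form a valid sequence from $\sigma'$.

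If all remaining supports were within distance $L^4/4-3\ell$ of $o$, the same sequence would be valid from $\sigma$. This contradicts $\sigma\in\caG$. Hence some remaining support reaches further.

The maximal distance of a support from $o$ is at most $\ell$ for the last move, and it changes by at most $2\ell$ along a link. It therefore takes a value in each interval $[4\ell i,4\ell i+2\ell]$, $i=1,\dots,m$. Here we used $m\ell\le CL^3$. The corresponding $m$ moves have disjoint supports, so their vectors $k$ are linearly independent. Thus $\sigma$ is bad.

For the commutator, note that $[D,O]=[B,O]=0$ and $\|[E,O]\|\le10\eta$. If $\sigma\to\sigma+k$ is not a move, the corresponding matrix element of $Y_k$ is at most $\delta^{25}e^{-L^4}$. Hence
\begin{align*}
\|[Y_k,O]\|_2^2&=2^{-|Q|}\sum_\sigma|\langle\sigma+k|Y_k|\sigma\rangle|^2\,|O(\sigma+k)-O(\sigma)|^2\\
&\le4\delta^{50}\big(p_{\rm bad}+e^{-2L^4}\big).
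\end{align*}
Take square roots and sum over $k$, using \eqref{eq:K}.
\end{proof}

\section{Conclusion of the proof}\label{sec:concl}

\subsection{Probabilistic estimates}

We need two elementary lemmas, which are proven in the Appendix.

\begin{lemma}\label{lem:coord}
For every $q$-dimensional subspace $\Lambda\subset\mathbb R^Q$ there is a set $X\subset Q$ with $|X|=q$ such that $|\Pi_\Lambda v|\ge|v|/|Q|$ for all $v$ supported in $X$.
\end{lemma}

\begin{lemma}\label{lem:amp}
For oscillators, $\langle e^{I_x/8}\rangle\le2$. Moreover, for $t_1\ge1$,
\[
\nu\Big(\sup_{0\le t\le t_1}I_x(t)>M/2\Big)\le Ct_1e^{-M/32}.
\]
\end{lemma}

We now show that multiple resonances are rare. For oscillators we use the randomness of the state, and for spins that of the fields.

\begin{lemma}\label{lem:prosc}
For oscillators with $h\in\caA_o$, we have $\nu(\psi\in\caD,\ I_Q\in\caB)\le\delta^{m/2}$.
\end{lemma}

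\begin{proof}
There are at most $|\caK|^m\le\delta^{-m/8}$ choices of $\Lambda$. Fix one, and take $X$ from Lemma \ref{lem:coord}. If $I,I'\in[0,M]^Q$ differ only on $X$, then \eqref{eq:hess} gives
\[
|\Pi_\Lambda(\nabla D(I)-\nabla D(I'))|\ge g\big(|Q|^{-1}-J^{1/4}\big)|I-I'|\ge\frac{g\,|I-I'|}{2|Q|}.
\]
So, given the variables outside $X$, the condition $|\Pi_\Lambda\nabla D|\le2\delta^{9/10}$ confines $I_X$ to a set of diameter at most $8|Q|\delta^{9/10}/g\le\delta^{4/5}$.

On $\caD$, the conditional density of $\psi_X$ is proportional to $\exp(-\sum_{x\in X}(1+\beta h_x)I_x+w)$, where $|w|\le gL^C\le1$. It is therefore at most $C^m$. The total probability is at most $\delta^{-m/8}(C\delta^{4/5})^m\le\delta^{m/2}$.
\end{proof}

\begin{lemma}\label{lem:prspin}
For spins and every fixed $\sigma\in\{0,1\}^Q$,
\[
\Prob(\caA_o\text{ holds and }\sigma\text{ is bad})\le\delta^{m/5},\qquad\Prob(\caA_o\text{ holds and }\sigma\notin\caG)\le\delta^{1/2}.
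\]
\end{lemma}

\begin{proof}
If the reachable set is not contained in an affine space through $\sigma$, then some move leads out of that space. So, if $\sigma$ is bad, there are moves $\sigma^i\to\sigma^i+k_i$, $i=1,\dots,m$, with linearly independent $k_i$ and
\[
\sigma^i\in\sigma+\operatorname{span}(k_1,\dots,k_{i-1}).
\]
An affine space of dimension $i-1$ contains at most $2^{i-1}$ points of $\{0,1\}^Q$, since some $i-1$ coordinates determine its points. There are thus at most $(2^m|\caK|)^m$ such lists.

Fix a list, and let $\mathsf M$ be the matrix with rows $k_i$. The vector
\[
f(h)=\big(D(\sigma^i+k_i)-D(\sigma^i)\big)_{i\le m}
\]
must satisfy $|f(h)|\le\sqrt m\,\bar\delta$. By \eqref{eq:lip}, $f(h)-\mathsf Mh$ has Lipschitz constant at most $2\sqrt mJ^{3/4}$ on $\caA_o$.

The singular values of $\mathsf M$ are at most $s=\sqrt m\,bn$. Their product is $(\det\mathsf M\mathsf M^{t})^{1/2}\ge1$, because $\mathsf M$ is an integer matrix of rank $m$. Hence at least $q=\lceil m/2\rceil$ of them are at least $1/s$. This means that $|\mathsf Mv|\ge|\Pi_\Lambda v|/s$ for all $v$, for some $q$-dimensional $\Lambda$. Take $X$ from Lemma \ref{lem:coord}. For $h,h'\in\caA_o$ that differ only on $X$,
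\[
|f(h)-f(h')|\ge\frac{|h-h'|}{2s|Q|}.
\]
Given the other fields, $h_X$ is therefore confined to a set of diameter at most $4\sqrt m\,\bar\delta s|Q|\le\delta^{3/4}$. This has probability at most $\delta^{3m/8}$. Since $2^m|\caK|\le\delta^{-1/20-1/8}$, summing over the lists gives the first bound.

If $\sigma\notin\caG$, at least one move starts at $\sigma$. For a given $k$, vary a single field $h_y$ with $k_y\ne0$. By \eqref{eq:lip}, the probability that $\sigma\to\sigma+k$ is a move is at most $4\bar\delta$. Finally, $4\bar\delta|\caK|\le\delta^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:osc}}

Take $x=o$ and $h\in\caA_o$. By Lemma \ref{lem:amp}, outside a set of measure $\eta^2/2$ we have $I_y(t)\le M/2$ for all $y\in Q^+$ and $t\le\eta^{-1/4}$. Then $\psi'(t)=\Phi^{-1}(\psi(t))$ is a trajectory of $\caT H$ in $\caD$. Denote its actions by $I'$.

The map $\Phi$ preserves volume. On $\caD$ it changes $\beta H+\sum_yI_y$ by at most $J^{1/3}L^C\le\log2$. By invariance of $\nu$ and Lemma \ref{lem:prosc}, the probability that $I'(t)\in\caB$ at a given time is therefore at most $2\delta^{m/2}$. By \eqref{eq:par}, the union over the integer times has probability at most $\eta^2/2$.

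So Proposition \ref{prop:osc} applies outside a set of measure $\eta^2\le T^{-8}$. By item 4 of Proposition \ref{prop:nf},
\begin{equation}\label{eq:back}
\sum_{y}|I_y(t)-I'_y(t)|\le J^{1/3}L^C\le J^{1/4}/4 .
\end{equation}
Hence $|I_o(t)-I_o(0)|\le\delta^{1/2}+J^{1/4}/2\le J^{1/4}$ for $t\le T$. \qed

\subsection{Proof of Theorem \ref{thm:spin}}

Take $x=o$. Average Lemma \ref{lem:prspin} over $\sigma$ and use Markov's inequality and \eqref{eq:par}. With probability at least
\[
1-2J^{1/40}-\eta^4-\delta^{1/4}\ge1-J^{1/50},
\]
the event $\caA_o$ holds, $p_{\rm bad}\le\eta^2$, and the fraction of configurations outside $\caG$ is at most $\delta^{1/4}$. Define
\[
\tau_o=\caT^{-1}O .
\]
It is Hermitian, it is supported in $Q$, and its norm is at most $1$. By item 3 of Proposition \ref{prop:nf},
\[
\|\tau_o-Z_o\|_2=\|O-\caT Z_o\|_2\le\delta^{1/8}+J^{1/3}\le J^{1/4}.
\]
We now undo the rescaling of $H$ by $1/2$. Proposition \ref{prop:spin} gives $\|[H,\tau_o]\|_2\le24\eta\le T^{-2}$. \qed

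\subsection{Proof of Theorem \ref{thm:current}}

The first claim follows, on the same event as in the proof of Theorem \ref{thm:osc}, from \eqref{eq:back} and the bound on $\caN$ in Proposition \ref{prop:osc}.

By stationarity and Lemma \ref{lem:amp}, $\langle\caJ_x(t)^4\rangle\le Ct^4$. So, for $h\in\caA_x$ and $t\le T$, the Cauchy-Schwarz inequality gives
\[
\langle\caJ_x(t)^2\rangle\le J^{1/2}+CT^2T^{-4}\le2J^{1/2}.
\]
For a general $x$, let $x'$ be the first site $x'\ge x$ for which $\caA_{x'}$ holds. If there is none, let $x'$ be the right end of the chain, where $\caJ_{x'}=0$. Since
\[
\caJ_{x'}(t)-\caJ_x(t)=\sum_{x<y\le x'}\big(I_y(0)-I_y(t)\big),
\]
we get $\langle\caJ_x(t)^2\rangle\le4J^{1/2}+C(x'-x)^2$.

The events $\caA_y$ are independent for sites more than $2L^4$ apart. Hence
\[
\Prob(x'-x>s)\le(2g^{1/40})^{1+\lfloor s/(3L^4)\rfloor},
\]
and $\mathbb E(x'-x)^2\le CL^8g^{1/40}$. This proves the second claim. \qed

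\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:coord}]
Let $U$ be a $|Q|\times q$ matrix whose columns form an orthonormal basis of $\Lambda$. Choose $q$ rows $X$ such that the square submatrix $U_X$ has the largest possible $|\det U_X|$. By Cramer's rule, all entries of $UU_X^{-1}$ have modulus at most $1$. Hence
\[
\|U_X^{-1}\|=\|UU_X^{-1}\|\le\sqrt{q|Q|}\le|Q| .
\]
For $v$ supported in $X$ we get $|\Pi_\Lambda v|=|U_X^tv|\ge|v|/|Q|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:amp}]
We use the Brascamp-Lieb inequality \cite{BL} in the following form. If a probability measure on Euclidean space has density proportional to $e^{-U}$ with $\nabla^2U\ge\mathrm{Id}$, then each coordinate has variance at most $1$.

For $J\le1/(4d)$, the function $U=\beta H+\sum_xI_x$ satisfies this assumption in the real coordinates $\operatorname{Re}\psi_x,\operatorname{Im}\psi_x$. It still does after a linear function is added. So for each coordinate $\xi$, the second derivative of $s\mapsto\log\langle e^{s\xi}\rangle$ is at most $1$. By symmetry $\langle\xi\rangle=0$, and hence $\langle e^{s\xi}\rangle\le e^{s^2/2}$. Averaging over a Gaussian $s$ gives $\langle e^{\xi^2/4}\rangle\le\sqrt2$. The Cauchy-Schwarz inequality then gives $\langle e^{I_x/8}\rangle\le2$.

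Put $f=e^{I_x/16}$. We have $|\dot I_x|\le2J|\psi_x|\sum_y|\psi_y|$, where $y$ runs over the neighbours of $x$. Hence $\langle|\dot f|\rangle\le C$. By stationarity,
\[
\Big\langle\sup_{0\le t\le t_1}f(t)\Big\rangle\le\langle f\rangle+t_1\langle|\dot f|\rangle\le Ct_1 .
\]
Markov's inequality finishes the proof.
\end{proof}

\end{document}
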